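\documentclass[11pt]{article}
\usepackage{mathptmx,amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\rank}{rank}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hy}{\mathbf H}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\n}{\mathfrak n}
\newcommand{\Or}{\mathcal O}
\newcommand{\Dc}{\mathcal D}
\newcommand{\He}{\mathsf T}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\iip}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title{\textbf{Almost length equivalence of arithmetic surfaces}}
\author{Claude}
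\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A cover of a hyperbolic surface is called almost length equivalent to it when almost every closed geodesic of the base has the length of some closed geodesic of the cover. We show that every arithmetic hyperbolic surface is almost length equivalent to its congruence closure. We also show that a compact subsurface of a congruence surface is almost length equivalent to the whole surface, provided that its critical exponent exceeds an absolute constant $\delta_0<1$. An arbitrary convex cocompact cover of such exponent carries a positive proportion of the lengths. As an application, almost every integer is the trace of a continued fraction matrix with absolutely bounded partial quotients.
\end{abstract}

\section{Introduction}

Let $X=\Lambda\backslash\Hy$ be an oriented hyperbolic surface, where cone points are allowed. A closed geodesic is a conjugacy class of hyperbolic elements $\gamma\in\Lambda$. We write $\ell(\gamma)$ for its length and $\ell_0(\gamma)$ for the length of its primitive root. The \textbf{length set} $L(X)$ is the set of the numbers $\ell(\gamma)$, and the \textbf{weighted multiplicity} of a length is
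\[ m_X(\ell)=\sum_{\ell(\gamma)=\ell}\ell_0(\gamma). \]
If $X$ has finite area, the prime geodesic theorem says that $\sum_{\ell\le T}m_X(\ell)\sim e^T$. A cover $Y\to X$, of finite or infinite degree, has $L(Y)\subset L(X)$, and we put
\[ d_Y(T)=\sum_{\ell\le T,\ \ell\in L(Y)}m_X(\ell)\Big/\sum_{\ell\le T}m_X(\ell). \]
Up to $o(1)$, this is the proportion of the closed geodesics of $X$ of length at most $T$ whose length occurs on $Y$. We call $Y$ \textbf{almost length equivalent} to $X$ if $d_Y(T)\to1$.

A good deal is lost when multiplicities are forgotten. Schmutz \cite{Sc} found covers of the modular surface with equal length sets and different areas. Leininger, McReynolds, Neumann and Reid \cite{LMNR} found pairs of covers with equal length sets and arbitrarily large volume ratio over every finite volume hyperbolic manifold. Their covers come from specially chosen subgroups of finite groups, and they are length equivalent for every metric on the base.

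For arithmetic metrics much more is expected. The asymptotic length-saturation conjecture of Kontorovich and Zhang \cite{KZ} predicts, roughly, that a sufficiently large subgroup of an arithmetic group has almost all the lengths that congruence conditions allow, even when its index is infinite. They proved this for Zariski dense covers of the modular surface which have a cusp. There is a parallel local-global conjecture of Bourgain and Kontorovich \cite{BK4} for the traces of continued fraction semigroups, motivated by questions of McMullen \cite{Mc}. These semigroups have no parabolic elements. The circle method gives density one for their matrix entries \cite{BK1}, and there are sieve results for their traces \cite{BK2,BK4}. As far as we know, however, their traces were not known to have positive density, and saturation was not known for general closed non-congruence surfaces.

In this paper we prove saturation theorems which need no cusp. Let $k$ be a totally real number field, $B$ a quaternion algebra over $k$ which is split at exactly one real place, and $\Or$ a maximal order of $B$. For a non-zero ideal $\n$, let $\Lambda(\n)$ be the image in $G=\PSL(2;\R)$ of the norm one elements of $\Or$ congruent to $1$ modulo $\n$. A lattice in $G$, or its quotient surface, is \textbf{arithmetic} if it is commensurable with some $\Lambda(\n)$, and \textbf{congruence} if it contains one. The \textbf{congruence closure} of an arithmetic lattice is the smallest congruence lattice containing it.

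\begin{thm}\label{T:finite}
Let $Y$ be an arithmetic hyperbolic surface and $X$ its congruence closure. Then
\[ \sum_{\ell\le T}|m_Y(\ell)-m_X(\ell)|=o(e^T). \]
In particular, $Y$ is almost length equivalent to $X$.
\end{thm}

Our main result concerns covers of infinite degree, to which only an exponentially small fraction of the closed geodesics lift. Let $\Gamma<\Lambda$ be convex cocompact, that is, finitely generated without parabolic elements, and let $C\subset\Hy$ be the convex hull of its limit set. We call $\Gamma$ \textbf{embedded} if the translates $\lambda C$, for $\lambda\Gamma\in\Lambda/\Gamma$, have disjoint interiors. The fundamental group of a compact subsurface with geodesic boundary is embedded.

\begin{thm}\label{T:thin}
There are absolute constants $\delta_0<1$ and $c>0$ with the following property. Let $X=\Lambda\backslash\Hy$ be a congruence surface, let $\Gamma<\Lambda$ be convex cocompact with critical exponent $\delta>\delta_0$, and let $Y=\Gamma\backslash\Hy$. Then
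\begin{itemize}
\item[(a)] $\liminf_{T\to\infty}d_Y(T)>0$;
\item[(b)] if $\Gamma$ is embedded, then $d_Y(T)=1-O(e^{-cT})$, and indeed
\[ \sum_{\ell\le T}\bigl|m_Y(\ell)-e^{(\delta-1)\ell}m_X(\ell)\bigr|=O\bigl(e^{(\delta-c)T}\bigr). \]
\end{itemize}
\end{thm}

The density $d_Y$ weights each length by its multiplicity on $X$, whereas the conjectures above count each length once. Over the modular surface, known estimates for class numbers remove the weights.

\begin{thm}\label{T:modular}
Let $\delta_0$ and $c$ be as in Theorem \ref{T:thin}.
\begin{itemize}
\item[(a)] The absolute values of the traces of a convex cocompact subgroup of $\PSL(2;\Z)$ with exponent $\delta>\delta_0$ form a set of positive lower density in $\mathbb N$.
\item[(b)] For every $\eps>0$ there is a $K$ such that all but $O(N^{1-c})$ of the positive integers $t\le N$ are the trace of at least $t^{1-\eps}$ matrices
\[ \begin{pmatrix}a_1&1\\1&0\end{pmatrix}\cdots\begin{pmatrix}a_{2r}&1\\1&0\end{pmatrix},\qquad r\ge1,\quad a_i\in\{1,\dots,K\}. \]
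\end{itemize}
\end{thm}

Thus the closed geodesics lying in one fixed compact part of the modular surface realize almost all of its lengths.

The proofs do not use the circle method. Hecke correspondences carry closed geodesics to closed geodesics of the same length, and we show that almost every closed geodesic has a Hecke neighbor which lifts to $Y$. Moving geodesics by split primes goes back to Linnik \cite{Li}, and our second moment argument resembles the criterion of Daboussi and K\'atai \cite{Ka,BSZ}. The work lies in showing that different neighbors lift independently of one another.

For finite covers we deduce this from a congruence subgroup theorem of Prasad and Rapinchuk \cite{PR}, by a variant of Serre's amalgam argument for non-congruence subgroups (see \cite{Th,CDT}). For infinite covers, exponentially many neighbors are needed. We show that two Hecke translates of $\Gamma$ intersect with exponent at most $2\delta-1+o(1)$, and that the resulting surfaces of infinite area have boundedly many small eigenvalues.

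The final section records what remains open.

\section{Hecke correspondences}

Throughout, $X=\Lambda\backslash\Hy$ is a congruence surface.

\subsection{Covers and characters}

For class functions $F,F'$ on the hyperbolic elements of $\Lambda$, set
\[ \ip{F,F'}_\ell=\sum_{\ell(\gamma)=\ell}\ell_0(\gamma)F(\gamma)\overline{F'(\gamma)}, \]
the sum being over conjugacy classes. A $\Lambda$--set $\Omega$ determines a cover $Z(\Omega)=\Lambda\backslash(\Hy\times\Omega)$ of $X$, which may be disconnected. Let $f_\Omega(\gamma)$ be the number of fixed points of $\gamma$ on $\Omega$. The centralizer of $\gamma$ is generated by its primitive root, and an orbit of size $j$ on the fixed points gives a closed lift of primitive length $j\ell_0(\gamma)$. Hence
\begin{equation}\label{eq:char}
m_{Z(\Omega)}(\ell)=\ip{f_\Omega,1}_\ell,\qquad f_{\Omega\times\Omega'}=f_\Omega f_{\Omega'}.
\end{equation}

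We use two forms of the prime geodesic theorem (see \cite{Iw,Sa1}). The first is
\begin{equation}\label{eq:pgt}
\sum_{\ell\le T}m_X(\ell)=e^T+O(e^{4T/5}).
\end{equation}
The second is its Chebotarev form. If $F,F'$ are class functions of a finite quotient of $\Lambda$, with usual inner product $(F,F')$, then
\begin{equation}\label{eq:cheb}
\sum_{\ell\le T}\ip{F,F'}_\ell=\bigl((F,F')+o(1)\bigr)e^T.
\end{equation}

\subsection{Good primes}

The group $\Lambda$ lies in $B^\times/k^\times$. Choose $\n$ so that $\Lambda(\n)<\Lambda$, and so that at each finite place $v\nmid\n$ the algebra $B$ splits and $\Lambda$ normalizes $\Or_v$. Fix an open subgroup $W$ of $\prod_{v\mid\n}\Or_v^\times$ so small that all $\Lambda$--conjugates of its elements are congruent to $1$ modulo $\n$.

There is a ray class field of $k$ such that every prime $\p\nmid\n$ which splits completely in it has a totally positive generator that is the reduced norm of an element of $W$. We call these primes \textbf{good}. They have positive density. For good $\p$, the Hasse--Schilling norm theorem and strong approximation give an element $\beta\in\Or\cap W$ whose reduced norm is that generator. Put
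\[ \Dc_\p=\Lambda\beta\Lambda\subset G,\qquad \Sigma_\p=\Dc_\p/\Lambda. \]
Let $v_\p$ be the vertex corresponding to $\Or_\p$ in the tree of $\SL(2;k_\p)$, and write $|\p|$ for the norm of $\p$.

\begin{lemma}\label{L:hecke}
Let $\p,\q$ be good primes.
\begin{itemize}
\item[(i)] The $\Lambda$--set $\Sigma_\p$ is the set $\mathbb P^1(\F_\p)$ of neighbors of $v_\p$, and $\Dc_\p^{-1}=\Dc_\p$.
\item[(ii)] The group $\Lambda$ has one orbit on $\Sigma_\p\times\Sigma_\q$ if $\p\ne\q$, and two if $\p=\q$. The stabilizers are congruence lattices.
\end{itemize}
\end{lemma}

\begin{proof}
By strong approximation, $\Lambda(\n)$ is transitive on the neighbors of $v_\p$, one of which is $\beta v_\p$. Suppose that $\lambda\in\Lambda$ fixes $\beta v_\p$. Then $\lambda^{-1}\beta^{-1}\lambda\beta$ has norm one, fixes $v_\p$, is integral away from $\p$, and is congruent to $1$ modulo $\n$. It therefore lies in $\Lambda(\n)$, and so $\lambda$ fixes the coset $\beta\Lambda$. This identifies $\Sigma_\p$.

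In $G$ the inverse of $\beta$ is its quaternionic conjugate $\bar\beta$. Choose $\lambda\in\Lambda(\n)$ with $\lambda\beta v_\p=\bar\beta v_\p$. As before $\bar\beta^{-1}\lambda\beta\in\Lambda(\n)$, so $\beta^{-1}\in\Dc_\p$. Part (ii) follows from (i) and strong approximation.
\end{proof}

We denote by $\He_\p$ both the Hecke operator on $L^2(\Lambda\backslash G)$ and its analogue on class functions:
\[ \He_\p F(x)=\sum_{\alpha\Lambda\in\Sigma_\p}F(\alpha^{-1}x),\qquad
\He_\p F(\gamma)=\sum_{\alpha\Lambda\in\Sigma_\p,\ \alpha^{-1}\gamma\alpha\in\Lambda}F(\alpha^{-1}\gamma\alpha). \]
Thus $\He_\p f_{\Lambda/\Gamma}=f_{\Dc_\p/\Gamma}$ for $\Gamma<\Lambda$, and in particular $\He_\p1=f_{\Sigma_\p}$.

The automorphic input is the following standard consequence of the theorems of Gelbart--Jacquet \cite{GJ} and Jacquet--Langlands \cite{JL}; see \cite{Vi,COU}.

\begin{thm}\label{T:gap}
On every congruence surface the Laplacian is at least $3/16$ on the functions of mean zero. On the functions of mean zero in $L^2(\Lambda\backslash G)$, the norm of $\He_\p$ is at most $2|\p|^{3/4}$.\qed
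\end{thm}

For a finite set $P$ of good primes, let $A=|P|^{-1}\sum_{\p\in P}\He_\p$.

\begin{lemma}\label{L:adj}
The operators $\He_\p$ are self-adjoint for each form $\ip{\ ,\ }_\ell$. In particular,
\begin{equation}\label{eq:basic}
\ip{F,1}_\ell=\ip{F,1-A1}_\ell+\ip{AF,1}_\ell .
\end{equation}
\end{lemma}

\begin{proof}
As in \eqref{eq:char}, $\ip{\He_\p F,F'}_\ell$ is the sum of $\ell_0(\gamma)F(\beta^{-1}\gamma\beta)\overline{F'(\gamma)}$ over the conjugacy classes of length $\ell$ in $\Lambda\cap\beta\Lambda\beta^{-1}$, with $\ell_0$ computed in that group. Conjugation by $\beta$ preserves lengths, and turns this into the corresponding sum for $\beta^{-1}$ with the roles of $F$ and $F'$ exchanged. Since $\beta^{-1}\in\Dc_\p$, that sum is $\ip{F,\He_\p F'}_\ell$.
\end{proof}

\subsection{Examples}

The congruence completion of $\Lambda$ has finite abelianization. So, for all but finitely many primes $p$, every cyclic cover of $X$ of degree $p$ has congruence closure $X$. Only one closed geodesic in $p$ lifts to such a cover, but by Theorem \ref{T:finite} almost every length occurs on it.

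Examples for Theorem \ref{T:thin}(b) are obtained by cutting.

\begin{lemma}\label{L:cut}
Let $\mathcal L$ be a non-empty $\Lambda$--invariant union of disjoint geodesics in $\Hy$, forming finitely many orbits. Suppose that each is an axis of $\Lambda$ or joins two cusps, and that every cusp is an endpoint of one of them. Suppose also that the $1$--neighborhood of the image of $\mathcal L$ in $X$ has area at most $\eps\area(X)$, where $\eps<1/8$. Then the stabilizer of some component of $\Hy-\mathcal L$ is convex cocompact and embedded, with exponent at least $1-3\eps$.
\end{lemma}

\begin{proof}
The stabilizer $\Gamma$ of a component $V$ is finitely generated, since $\Gamma\backslash V$ has finite type. It has no parabolic element, for otherwise the convex set $V$ would contain a horoball at a cusp. Its hull lies in the closure of $V$, so it is embedded.

The function $\min(1,d(\cdot,\mathcal L))$ on $X$ has Rayleigh quotient at most $\eps/(1-\eps)<1/4$. The same is then true of its restriction to some $\Gamma\backslash V$, which we extend by zero to $\Gamma\backslash\Hy$. By the theorem of Elstrodt and Patterson \cite{Pa}, $\delta>1/2$ and $\delta(1-\delta)\le\eps/(1-\eps)$.
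\end{proof}

For instance, a closed surface of genus $g$ has a systole of length $O(\log g)$. Hence, on every closed congruence surface of large enough genus, almost every length is the length of a geodesic which does not cross a chosen systole.

\section{Proofs of main results}

\subsection{Independence of Hecke neighbors}

We need one independence statement for finite covers and one for infinite covers. A representation of $\Lambda$ with finite image is called \textbf{congruence} if its kernel is a congruence lattice.

\begin{thm}\label{T:orth}
Let $\chi$ be the character of an irreducible non-congruence representation of $\Lambda$ with finite image. Then there is an infinite set of good primes $\p$ for which the characters $\He_\p\chi$ are pairwise orthogonal.
\end{thm}

Now let $\Gamma<\Lambda$ be convex cocompact with exponent $\delta=1-\eta$. Let $M\ge3$, and let $\p,\q$ be good primes, possibly equal, with norms in $[M,2M]$. We consider two kinds of $\Lambda$--set $\Omega$, each with its natural map to a finite $\Lambda$--set $\Sigma$:
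\begin{itemize}
\item[(I)] $\Omega=\Lambda/\Gamma\times\Sigma$, where $\Sigma$ is a point, $\Sigma_\p$, or $\Sigma_\p\times\Sigma_\q$;
\item[(II)] $\Omega=\Dc_\p/\Gamma\times\Dc_\q/\Gamma$, where $\Sigma=\Sigma_\p\times\Sigma_\q$.
\end{itemize}
For $h\in C_c^\infty(-1,1)$ and $T\ge2$, put
\[ J(s)=\int h(u-T)e^{su}\,du. \]
Implied constants may depend on $\Lambda$, $\Gamma$ and $h$, but never on $\p$, $\q$, $M$ or $T$.

\begin{thm}\label{T:count}
There is an absolute constant $\kappa\in(0,1/24)$ such that the following holds whenever $\eta\le\kappa/10$. For each $\Omega$ as above there are numbers $s_1\ge\dots\ge s_b$ in $[1-3\kappa,\delta]$, with $0\le b=O(1)$, such that
\begin{equation}\label{eq:count}
\sum_\ell h(\ell-T)\,m_{Z(\Omega)}(\ell)=\sum_{j=1}^bJ(s_j)+O\bigl(M^2e^{(1-\kappa)T}\bigr).
\end{equation}
Moreover:
\begin{itemize}
\item[(i)] in case (I), $b\ge1$ and $s_1=\delta$;
\item[(ii)] if $\Gamma$ is embedded and $\Lambda$ is transitive on $\Sigma$, then $b\le1$;
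\item[(iii)] in case (II) with $\p\ne\q$, every $s_j$ is at most $1-2\eta+O(1/\log M)$, and at most $1-2\eta+O(M^{-\kappa})$ if $\Gamma$ is embedded.
\end{itemize}
\end{thm}

These two theorems are proved in \S\ref{S:orth} and \S\ref{S:count}. We first deduce the main results from them.

\subsection{Completion of proofs}

\begin{proof}[Proof of Theorem \ref{T:finite}]
Write $Y=\Gamma\backslash\Hy$. A $\Gamma$--fixed vector in a congruence representation of $\Lambda$ is fixed by a congruence lattice containing $\Gamma$, hence by $\Lambda$. So $f_{\Lambda/\Gamma}-1$ is a sum of irreducible non-congruence characters $\chi$. By \eqref{eq:char}, it suffices to show that $\sum_{\ell\le T}|\ip{\chi,1}_\ell|=o(e^T)$ for each of them.

Let $P$ be a finite set of the primes given by Theorem \ref{T:orth}. By Lemma \ref{L:hecke}(ii) the characters $\He_\p1-1$ are orthonormal, so $(1-A1,1-A1)=1/|P|$. Since $|\He_\p\chi|\le\chi(1)\He_\p1$ pointwise, we also have $(A\chi,A\chi)\le2\chi(1)^2/|P|$. Now \eqref{eq:basic}, the Cauchy--Schwarz inequality and \eqref{eq:cheb} give
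\[ \limsup_{T\to\infty}\ e^{-T}\sum_{\ell\le T}|\ip{\chi,1}_\ell|\le\frac{1+\sqrt2\,\chi(1)}{\sqrt{|P|}}, \]
and $|P|$ can be taken arbitrarily large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:thin}]
Take $\delta_0=1-\kappa/10$ and $c=\kappa^2/8$. Fix $h\ge0$ with $h\ge1$ on $[-1/2,1/2]$, and write
\[ \iip{F,F'}=\sum_\ell h(\ell-T)\ip{F,F'}_\ell,\qquad f=f_{\Lambda/\Gamma}. \]
For large $T$, let $M=e^{\kappa T/3}$ and let $P$ consist of the good primes with norm in $[M,2M]$. Then $|P|\gg M/T$, and the error in \eqref{eq:count} is $O(E)$, where
\[ E=e^{(1-\kappa/3)T}\le e^{(1-2\eta-2c)T}. \]
By \eqref{eq:char}, case (I) of Theorem \ref{T:count} evaluates $\iip{f,1}$, $\iip{f,\He_\p1}$ and $\iip{f,\He_\p1\cdot\He_\q1}$, and case (II) evaluates $\iip{\He_\p f,\He_\q f}$. All of these are $O(e^{\delta T})$. In particular, the terms with $\p=\q$ contribute
\begin{equation}\label{eq:diag}
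O(e^{\delta T}/|P|)=O\bigl(e^{(1-2\eta-2c)T}\bigr)
\end{equation}
to each of $\iip{Af,Af}$ and $\iip{f,(A1)^2}$.

(a). By Lemma \ref{L:adj} and Theorem \ref{T:count}(i), $\iip{Af,1}=\iip{f,A1}\gg e^{\delta T}$. Since $T/\log M$ is constant, Theorem \ref{T:count}(iii) and \eqref{eq:diag} give $\iip{Af,Af}\ll e^{(2\delta-1)T}$. If $Af(\gamma)\ne0$, then a $G$--conjugate of $\gamma$ lies in $\Gamma$, so $\ell(\gamma)\in L(Y)$. The Cauchy--Schwarz inequality therefore gives
\[ \sum_{\ell\in L(Y)}h(\ell-T)m_X(\ell)\ge\frac{\iip{Af,1}^2}{\iip{Af,Af}}\gg e^T, \]
which proves (a).

(b). Let $\mu$ be the class function $e^{-\eta\ell(\gamma)}$, and let $I=J(1-2\eta)\asymp e^{(1-2\eta)T}$. For $\p\ne\q$ we have
\begin{align*}
\iip{\He_\p f,\He_\q f}&\le I\bigl(1+O(TM^{-\kappa})\bigr)+O(E),\\
\iip{\He_\p f,\mu}&=I+O(E),\\
\iip{\mu,\mu}&=I+O(E).
\end{align*}
The first line follows from parts (ii) and (iii) of Theorem \ref{T:count}. For the second, note that $\ip{\He_\p f,\mu}_\ell=e^{-\eta\ell}\ip{f,\He_\p1}_\ell$, and apply parts (i) and (ii) with the test function $h(u)e^{-\eta u}$. The third follows from \eqref{eq:pgt}. When we expand the square and use \eqref{eq:diag}, the main terms cancel, leaving
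\begin{equation}\label{eq:var1}
\iip{Af-\mu,Af-\mu}\ll e^{(1-2\eta-2c)T}.
\end{equation}
Similarly, $\iip{f,1}$, $\iip{f,\He_\p1}$ and $\iip{f,\He_\p1\cdot\He_\q1}$ all equal $J(\delta)+O(E)$ when $\p\ne\q$. Hence
\begin{equation}\label{eq:var2}
\iip{f,(1-A1)^2}\ll e^{(\delta-2c)T}.
\end{equation}
By \eqref{eq:basic},
\[ m_Y(\ell)-e^{-\eta\ell}m_X(\ell)=\ip{f,1-A1}_\ell+\ip{Af-\mu,1}_\ell. \]
Since $f\ge0$, the sum of the absolute values of the left side over $|\ell-T|\le1/2$ is at most
\[ \iip{f,1}^{1/2}\iip{f,(1-A1)^2}^{1/2}+\iip{1,1}^{1/2}\iip{Af-\mu,Af-\mu}^{1/2}. \]
By \eqref{eq:var1} and \eqref{eq:var2} this is $O(e^{(\delta-c)T})$, and summing over unit intervals gives the displayed estimate in (b). The terms of that estimate with $m_Y(\ell)=0$ give the bound for $1-d_Y(T)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:modular}]
Let $X$ be the modular surface, and let $\ell_t=2\log t+O(1)$ be the length corresponding to the trace $t\ge3$. Let $g(t)$ be the number of primitive conjugacy classes of trace $t$ in $\PSL(2;\Z)$.

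(a). Imprimitive geodesics are negligible in \eqref{eq:pgt}. So, by Theorem \ref{T:thin}(a), the sum of $g(t)\log t$ over those $t\le N$ which are traces of the subgroup is $\gg N^2$. Peter's mean square theorem \cite{Pe} gives $\sum_{t\le N}(g(t)\log t)^2\ll N^3$. By the Cauchy--Schwarz inequality there are $\gg N$ such $t$.

(b). Fix a large prime $p$. Let $X_1$ and $X_2$ be the congruence covers of $X$ given by a Borel subgroup and a non-split torus of $\SL(2;\F_p)$. They have degrees $p+1$ and $p(p-1)$, and they have $2$ and $p-1$ cusps respectively, all of width at most $p$.

For each cusp of $X_i$ choose an edge of the Farey tessellation which ends there. The $1$--neighborhood of the image of one edge in $X_i$ has area $O(\log p)$. Indeed, at either end, the part below height $p$ has area $O(\log p)$, and the entire cusp above that height has area at most $1$. Lemma \ref{L:cut} now gives embedded convex cocompact covers $Y_i\to X_i$ with exponents $\delta_i=1-O(p^{-1}\log p)$. We take $p$ so large that $\delta_i>\max(\delta_0,1-\eps/8)$.

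Every element of $\SL(2;\F_p)$ is conjugate into one of the two subgroups, so $m_{X_1}+m_{X_2}\ge m_X$ by \eqref{eq:char}. Put $\eps'=\min(c,\eps/4)$. The classes of primitive binary quadratic forms of discriminant $t^2-4$ give distinct closed geodesics of length $\ell_t$ (see \cite{Sa2}). The class number formula and Siegel's theorem therefore give $m_X(\ell_t)\gg t^{1-\eps'}$.

For each $t\in[N/2,N]$, choose $i$ with $m_{X_i}(\ell_t)\ge m_X(\ell_t)/2$. If
\[ m_{Y_i}(\ell_t)<\tfrac12e^{(\delta_i-1)\ell_t}m_{X_i}(\ell_t), \]
then $t$ contributes $\gg N^{2\delta_i-1-\eps'}$ to a sum which is $O(N^{2\delta_i-2c})$ by Theorem \ref{T:thin}(b). This can happen for only $O(N^{1-c})$ values of $t$. For the others, $m_{Y_i}(\ell_t)\gg t^{1-\eps/2}$.

The compact core of $Y_i$ maps to $X$ with bounded multiplicity. So for these $t$ we obtain $\gg t^{1-\eps/2}/\log t$ closed geodesics of trace $t$, all in a fixed compact subset of $X$. Each is conjugate in $\GL(2;\Z)$ to a product as in the statement, with the $a_i$ bounded in terms of the compact set (see \cite{BK2}), and at most two give the same product. Summing the exceptions over dyadic ranges completes the proof.
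\end{proof}

\section{Proof of Theorem \ref{T:orth}}\label{S:orth}

For a set $S$ of good primes, let $\Delta_S$ be the group of norm one elements of $B$ which lie in $\Or_v$ for every finite $v\notin S$ and are congruent to $1$ modulo $\n$. Write $\Delta=\Delta_\emptyset$. This group maps onto $\Lambda(\n)$, so representations of $\Lambda$ restrict to it.

We need the following case of \cite[Theorem B]{PR}, which says that the congruence kernel is trivial when $S$ contains all but finitely many primes of a generalized arithmetic progression. The Margulis--Platonov property assumed there is known for quaternion algebras \cite{Ma}.

\begin{thm}[Prasad--Rapinchuk]\label{T:PR}
If $S$ contains all but finitely many good primes, then every finite index subgroup of $\Delta_S$ contains a principal congruence subgroup of $\Delta_S$.\qed
\end{thm}

\begin{lemma}\label{L:glue}
Let $\rho\colon\Delta\to Q$ be a homomorphism to a finite group. If $\rho$ extends to $\rho_\q\colon\Delta_{\{\q\}}\to Q$ for each $\q\in S$, then it extends to a homomorphism $\Delta_S\to Q$.
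\end{lemma}

\begin{proof}
Let $\mathcal G$ be the completion of $\Delta_S$ in the topology for which the finite index subgroups of $\Delta$ are a base at $1$. It contains the profinite completion $\widehat\Delta$ as an open subgroup, and $\rho$ extends to $\widehat\Delta$. There is a natural map $\pi$ from $\mathcal G$ onto the closure of $\Delta_S$ in the finite adelic group, and its kernel $\mathcal C$ lies in $\widehat\Delta$. By strong approximation, $\pi(\mathcal G)$ is generated by $\pi(\widehat\Delta)$ and the normal subgroups $\SL(2;k_\q)$, $\q\in S$.

Each $\rho_\q$ extends continuously to the closure $\mathcal G_\q$ of $\Delta_{\{\q\}}$. This closure contains $\widehat\Delta$ and $\pi^{-1}\SL(2;k_\q)$. The groups $\mathcal G_\q$ thus generate $\mathcal G$, and each of them normalizes $\mathcal C\cap\ker\rho$. After dividing by this subgroup, we may assume that $\rho$ is injective on $\mathcal C$.

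Let $N_\q$ be the kernel of $\rho_\q$ on $\pi^{-1}\SL(2;k_\q)$. Then $\pi$ is injective on $N_\q$. It maps $N_\q$ onto $\SL(2;k_\q)$, because the latter group has no proper subgroup of finite index. So $N_\q$ is the smallest finite index subgroup of the normal subgroup $\pi^{-1}\SL(2;k_\q)$, and is therefore normal in $\mathcal G$.

Let $N$ be the subgroup generated by the $N_\q$, so that $\mathcal G=\widehat\Delta N$. An element of $N$ is a finite product $\prod x_\q$ over distinct primes, with $x_\q\in N_\q$. If it lies in $\widehat\Delta$, then every $\pi(x_\q)$ is integral, so $x_\q\in\widehat\Delta$ and $\rho(x_\q)=1$. Thus $\rho$ is trivial on $\widehat\Delta\cap N$, and it extends to $\mathcal G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:orth}]
Let $\rho$ afford $\chi$, and let $Q=\rho(\Lambda)$. If $\Dc_\q=\Lambda\beta\Lambda$, then $\He_\q\chi$ is induced from the character $\gamma\mapsto\chi(\beta^{-1}\gamma\beta)$ of $\Lambda\cap\beta\Lambda\beta^{-1}$. We choose the primes one at a time. It suffices to show that, for any finite set $\mathcal R$ of irreducible representations with finite image, there are infinitely many good $\q$ for which $\He_\q\chi$ contains no member of $\mathcal R$.

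Suppose not. By Frobenius reciprocity, for every large good $\q$ there is a $\rho'\in\mathcal R$ such that $\rho$ and $\gamma\mapsto\rho'(\beta\gamma\beta^{-1})$ have a common constituent on $\Lambda\cap\beta^{-1}\Lambda\beta$.

For large $\q$ the kernels of $\rho$ and $\rho'$ are transitive on $\Sigma_\q$, since they are normal of bounded index and $\PSL(2;\F_\q)$ is simple. So restricting $\rho$ or $\rho'$ to the stabilizer of a point of $\Sigma_\q$ does not change its image. The two representations of $\Lambda\cap\beta^{-1}\Lambda\beta$ are therefore irreducible. After a change of basis they are equal, and then $\rho'(\Lambda)=Q$.

The action on the tree at $\q$ shows that $\Delta_{\{\q\}}$ is the amalgam of $\Delta$ and $\beta^{-1}\Delta\beta$ over their intersection \cite[II.1.4]{Se}. Hence $\rho|_\Delta$ extends to a homomorphism $\Delta_{\{\q\}}\to Q$, for all but finitely many good $\q$. By Lemma \ref{L:glue} and Theorem \ref{T:PR}, $\rho$ is congruence. This is a contradiction.
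\end{proof}

\section{Proof of Theorem \ref{T:count}}\label{S:count}

\subsection{The geometry of the covers}

Let $C$ be the hull of $\Gamma$. Since $\Gamma\backslash C$ is compact, each point of $\Hy$ is within distance $1$ of boundedly many of the translates $\lambda C$, $\lambda\Gamma\in\Lambda/\Gamma$. Let $D$ be the largest number of these translates with a common interior point. Thus $D=1$ when $\Gamma$ is embedded.

For $\omega\in\Omega$, let $\Gamma_\omega$ be its stabilizer. Let $Z$ be the union of those components $\Gamma_\omega\backslash\Hy$ of $Z(\Omega)$ for which $\Gamma_\omega$ is infinite. The other components have no closed geodesics, and no spectrum below $1/4$. Write $Z_0$ for the union of the convex cores of the components of $Z$, and $Z_R$ for its $R$--neighborhood.

In case (I) the hull of $\Gamma_\omega$ is a translate $\lambda C$. In case (II), with $\omega=(\alpha\Gamma,\alpha'\Gamma)$, it lies in $\alpha C\cap\alpha'C$. So, given $z\in\Hy$ and a point of $\Sigma$, at most $D^2$ of the $\omega$ above that point have $z$ in the interior of their hull, and $O(1)$ have $z$ within distance $1$ of it. In particular, $\area(Z_1)\ll|\Sigma|\ll M^2$. Also $f_\Omega\ll M^2$, since the axis of an element of $\Gamma_\omega$ lies in the hull.

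Each $\Gamma_\omega$ is conjugate in $G$ to a subgroup of $\Gamma$. These groups are therefore \emph{uniformly discrete}: the number of elements moving a given point by at most $2$ is $O(1)$. It follows that $Z_0$ is compact, and that $Z$ has $O(M^2)$ components and cone points. The complement of $Z_0$ consists of funnels. We record that
\begin{equation}\label{eq:crude}
\area(Z_R)\ll M^2e^R,\qquad \sum_{\ell\le x}m_Z(\ell)\ll M^2e^x.
\end{equation}

The spectrum of $Z$ below $1/4$ consists of finitely many eigenvalues \cite{LP}. A component has such an eigenvalue exactly when its exponent $s$ exceeds $1/2$. The lowest one is then $s(1-s)$, with a positive eigenfunction \cite{Pa}.

Put $\sigma=1-3\kappa$, and call an eigenvalue \textbf{small} if it is at most $\sigma(1-\sigma)$. We write the small eigenvalues as $s_j(1-s_j)$, where $s_1\ge\dots\ge s_b\ge\sigma$, and we choose real orthonormal eigenfunctions $\varphi_j$ with $\varphi_1\ge0$. Every component has exponent at most $\delta$, with equality in case (I). This gives $s_j\le\delta$ and assertion (i).

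\subsection{Small eigenvalues}

Let $Z^\circ$ be the set of points at distance more than $1$ from $Z-Z_0$.

\begin{lemma}\label{L:hardy}
There is an absolute constant $C_0$ such that every $u\in H^1(Z)$ satisfies
\[ \int_{Z-Z_0}u^2\le4\int_Z|\nabla u|^2,\qquad \int_{Z-Z^\circ}u^2\le C_0\int_Z|\nabla u|^2. \]
\end{lemma}

\begin{proof}
Use Fermi coordinates along a boundary geodesic of a hull, with $r>0$ on the outer half-plane. The area element is $\cosh r\,dr\,dx$. For compactly supported $v$ and $a\in\{0,1\}$,
\[ \int_{-a}^\infty v^2\cosh r\,dr=-2\int_{-a}^\infty vv'\,(\sinh r+\sinh a)\,dr. \]
By the Cauchy--Schwarz inequality, the left side is at most $4\int v'^2\cosh r\,dr$ if $a=0$, and at most $36\int v'^2\cosh r\,dr$ if $a=1$. The first case gives the first inequality.

The outer half-planes of a hull are disjoint. Those within distance $1$ of a point contain disjoint unit discs within distance $3$ of it, so their number is bounded by an absolute constant. The second case therefore gives the second inequality.
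\end{proof}

Let $\xi=\min(1,d(\cdot,Z-Z_0))$. A function $u$ in the span of the $\varphi_j$ has $\|\nabla u\|^2\le3\kappa\|u\|^2$. By Lemma \ref{L:hardy} we can fix an absolute constant $\kappa<1/24$ so small that every such $u$ satisfies
\begin{equation}\label{eq:cutoff}
\|\xi u\|^2\ge\tfrac12\|u\|^2,\qquad\|\nabla(\xi u)\|^2\le\tfrac1{66}\|\xi u\|^2.
\end{equation}
The next lemma transfers the spectral gap of the congruence surface $Z(\Sigma)$ to $Z$.

\begin{lemma}\label{L:rank}
Suppose that $\Lambda$ is transitive on $\Sigma$, and let $V=\area Z(\Sigma)$. Then $b\le3D^2/2$. If $b\ge1$, then $\int_{Z_0}\varphi_1\ge\frac12\sqrt V$.
\end{lemma}

\begin{proof}
Let $u_1,\dots,u_b$ be a real orthonormal basis of the span of the $\xi\varphi_j$, viewed as $\Lambda$--invariant functions on $\Hy\times\Omega$. For $x=(z,y)\in\Hy\times\Sigma$, let $U(x)$ be the matrix $(u_j(z,\omega))$, whose rows are indexed by the $\omega$ above $y$. It has at most $D^2$ non-zero rows. Its modulus $|U|=(U^tU)^{1/2}$ is a $b\times b$ matrix of rank at most $D^2$. This modulus is a function on $Z(\Sigma)$, and the integral of $|U|^2$ is the identity matrix.

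The Araki--Yamagami inequality \cite{AY} says that $U\mapsto|U|$ is $\sqrt2$--Lipschitz in the Hilbert--Schmidt norm. So $\int\|\nabla|U|\|^2\le b/33$ by \eqref{eq:cutoff}. Let $\bar U$ be the mean of $|U|$ over $Z(\Sigma)$. Theorem \ref{T:gap}, applied to each entry, gives
\begin{equation}\label{eq:poincare}
\int_{Z(\Sigma)}\bigl\||U|-\bar U\bigr\|^2\le\frac{16}3\cdot\frac b{33}\le\frac b6.
\end{equation}
Choose $x_0$ with $V\||U(x_0)|-\bar U\|^2\le b/6$. Then $\int\||U|-|U(x_0)|\|^2\le b/3$. If $\Pi$ is the orthogonal projection to the kernel of $|U(x_0)|$, we get
\[ b-D^2\le\rank\Pi=\int\bigl\||U|\,\Pi\bigr\|^2=\int\bigl\|(|U|-|U(x_0)|)\,\Pi\bigr\|^2\le b/3. \]
This proves the first claim.

For the second, apply the same construction to the single function $u=\xi\varphi_1/\|\xi\varphi_1\|$. Then \eqref{eq:poincare} gives $V\bar U^2\ge5/6$. Since $u\ge0$, we have $|U|\le\sum_\omega u(z,\omega)$, and so
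\[ \int_{Z_0}\varphi_1\ge\|\xi\varphi_1\|\int_Zu\ge\frac{V\bar U}{\sqrt2}\ge\frac12\sqrt V.\qedhere \]
\end{proof}

This proves assertion (ii). In general $\Sigma$ has at most two orbits, and the same argument over each of them gives $b\le3D^2$.

\begin{lemma}\label{L:decay}
For all $j$ and all $R>0$ we have $\int_{Z-Z_R}\varphi_j^2\le2e^{-R/2}$.
\end{lemma}

\begin{proof}
Let $r$ be the distance to $Z_0$, let $w=e^{\min(r,R)/4}$, and let $I=\int_{Z-Z_0}w^2\varphi_j^2$. The eigenvalue is at most $1/8$, so Lemma \ref{L:hardy} and integration by parts give
\[ I\le4\int|\nabla(w\varphi_j)|^2=4s_j(1-s_j)\int w^2\varphi_j^2+4\int|\nabla w|^2\varphi_j^2\le\frac{1+I}2+\frac I4. \]
Hence $I\le2$.
\end{proof}

\subsection{Counting closed geodesics}

We prove \eqref{eq:count} by integrating the pre-trace formula over $Z_R$, where $R=2\kappa T$. A reference for the transforms and orbital integrals is \cite{Iw}. Put
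\[ g(u)=2\sinh(|u|/2)\,h(|u|-T),\qquad \hat g(\tau)=\int g(u)e^{i\tau u}\,du, \]
and let
\[ \psi(d)=-\frac1{\sqrt2\,\pi}\int_d^\infty\frac{g'(u)\,du}{\sqrt{\cosh u-\cosh d}} \]
be the corresponding point-pair invariant. It vanishes for $d>T+1$. It is $O(1)$, because $g'\ll e^{T/2}$ and $\cosh u-\cosh d\gg e^T\min(1,u-d)$ on the support of the integrand. On each component of $Z$, the operator with kernel
\[ \Psi(z,z')=\sum_{\gamma\in\Gamma_\omega}\psi(d(z,\gamma z')) \]
is the function of the Laplacian which takes the value $\hat g(\tau)$ at $\frac14+\tau^2$.

\textbf{The spectral side.} At a small eigenvalue, $\hat g$ takes the value $J(s_j)+O(e^{T/2})$. On the rest of the spectrum $|\operatorname{Im}\tau|\le\sigma-\frac12$, and so $\hat g(\tau)\ll e^{\sigma T}(1+|\tau|)^{-4}$. By the local Sobolev inequality and uniform discreteness, evaluation at a point is uniformly bounded in the graph norm of the Laplacian. Therefore
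\[ \Psi(z,z)=\sum_j\bigl(J(s_j)+O(e^{T/2})\bigr)\varphi_j(z)^2+O(e^{\sigma T}). \]
With Lemma \ref{L:decay} and \eqref{eq:crude}, this gives
\[ \int_{Z_R}\Psi(z,z)=\sum_jJ(s_j)+O\bigl(e^{T-R/2}+M^2e^{R+\sigma T}\bigr). \]

\textbf{The geometric side.} The identity contributes $O(M^2e^R)$. Each of the $O(M^2)$ elliptic classes contributes $O(e^{T/2})$, since its integrand is supported on a disc of radius $T/2+O(1)$. If integrated over all of $Z$, the hyperbolic classes would contribute exactly
\[ \sum_\gamma\frac{\ell_0(\gamma)\,g(\ell(\gamma))}{2\sinh(\ell(\gamma)/2)}=\sum_\ell h(\ell-T)\,m_Z(\ell). \]

It remains to bound their integral over $Z-Z_R$. If $\gamma$ has length $\ell$ and $z$ is at distance $r$ from its axis, then
\[ \sinh(d(z,\gamma z)/2)=\cosh r\,\sinh(\ell/2). \]
Outside $Z_R$ we have $r\ge R$, so only classes with $\ell\le T-2R+O(1)$ occur. Since $\ell$ is bounded below, the same formula shows that the integrand of such a class is supported on a set of area $O(\ell_0(\gamma)e^{(T-\ell)/2})$ modulo the centralizer. By \eqref{eq:crude} the total is $O(M^2e^{T-R})$.

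As $R=2\kappa T$ and $\sigma=1-3\kappa$, every error above is $O(M^2e^{(1-\kappa)T})$. This proves \eqref{eq:count}.

\subsection{The exponent of an intersection}

It remains to prove assertion (iii). We are in case (II) with $\p\ne\q$, and we may assume that $b\ge1$. We compute one matrix coefficient in two ways.

Normalize Haar measure so that $\Lambda\backslash G$ has volume $\area(X)$, and let $a_r\in G$ be the diagonal element with translation length $r\ge0$. Fix a continuous, compactly supported function $u\ge0$ on $\Gamma\backslash\Hy$ with $u\ge1$ on the convex core, and regard it as a function on $\Gamma\backslash G$. Set
\[ F_r(x)=\sum_{\lambda\Gamma\in\Lambda/\Gamma}u(\lambda^{-1}x)\,u(\lambda^{-1}xa_r),\qquad
\theta(r)=\int_{\Lambda\backslash G}F_r=\int_{\Gamma\backslash G}u(x)u(xa_r)\,dx. \]
The sum has boundedly many non-zero terms, so $F_r=O(1)$ uniformly in $r$.

Define a function on $\Lambda\backslash(G\times\Omega)$ by
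\[ \Phi(x,\alpha\Gamma,\alpha'\Gamma)=u(\alpha^{-1}x)\,u(\alpha'^{-1}x). \]
It descends to a non-negative function on $Z(\Omega)$ which is at least $1$ on $Z_0$. Summing over $\Omega$ first, we see that the matrix coefficient $\ip{a_r\Phi,\Phi}$ is the integral of $\He_\p F_r\cdot\He_\q F_r$ over $\Lambda\backslash G$. Since $|\Sigma|=(|\p|+1)(|\q|+1)$, the Hecke bound of Theorem \ref{T:gap} gives
\begin{equation}\label{eq:mc}
|\Sigma|^{-1}\ip{a_r\Phi,\Phi}=\frac{\theta(r)^2}{\area(X)}+O(M^{-1/2}),
\end{equation}
uniformly in $r$. Taking $r=0$ shows that $\|\Phi\|^2\ll|\Sigma|$.

On the other hand, this matrix coefficient is the integral of the spherical function $\Xi_s(r)$, of eigenvalue $s(1-s)$, against the spectral measure of $\Phi$. Uniformly for $s\in[\sigma,1]$ we have the standard estimate
\[ \Xi_s(r)=\mathbf c(s)e^{-(1-s)r}+O(e^{-r/2}),\qquad\mathbf c(s)\asymp1. \]
On the rest of the spectrum, $|\Xi_s(r)|\le\Xi_\sigma(r)\ll e^{-3\kappa r}$. Put $\nu_j=\mathbf c(s_j)\ip{\Phi,\varphi_j}^2/|\Sigma|$. Then \eqref{eq:mc} becomes
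\begin{equation}\label{eq:compare}
\sum_j\nu_je^{-(1-s_j)r}=\frac{\theta(r)^2}{\area(X)}+O(e^{-3\kappa r})\qquad(0\le r\le\log M).
\end{equation}

All the $\nu_j$ are non-negative, and $\nu_1\gg1$ by the second claim of Lemma \ref{L:rank}. The spectral expansion on $\Gamma\backslash\Hy$ gives $\theta(r)\ll e^{-\eta r}$. Since $2\eta<3\kappa$, taking $r=\log M$ in \eqref{eq:compare} gives $M^{-(1-s_1)}\ll M^{-2\eta}$. Hence $s_1\le1-2\eta+O(1/\log M)$.

Finally, suppose that $\Gamma$ is embedded. By Lemma \ref{L:rank}, $b=1$. By the same lemma with $\Sigma$ a point, $\delta(1-\delta)$ is the only small eigenvalue of $\Gamma\backslash\Hy$. So $\theta(r)=\theta_0e^{-\eta r}+O(e^{-3\kappa r})$ with $\theta_0>0$, and \eqref{eq:compare} gives
\[ \nu_1e^{-(1-s_1)r}=\frac{\theta_0^2}{\area(X)}\,e^{-2\eta r}\bigl(1+O(e^{-\kappa r})\bigr). \]
Dividing the case $r=\log M$ by the case $r=\log M-1$, we find that $s_1=1-2\eta+O(M^{-\kappa})$. This completes the proof of Theorem \ref{T:count}.\qed

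\section{Final Remarks}

\subsection{Primitive lengths}

Length equivalence does not imply primitive length equivalence \cite{LMNR}. The distinction does not affect our asymptotic formulas, since the imprimitive geodesics of $Y$ contribute only $O(Te^{\delta T/2})$ to $\sum_{\ell\le T}m_Y(\ell)$. So in Theorems \ref{T:finite} and \ref{T:thin}(b), almost every closed geodesic of $X$ has the length of a \emph{primitive} closed geodesic of $Y$.

\subsection{Subgroups which are not embedded}

For a general $\Gamma$ we obtain only a positive proportion of the lengths. No more can hold if $\Gamma$ misses some residue class of traces of $\Lambda$. When there is no congruence obstruction, the missing step in our argument is to show that $b\le1$ in Theorem \ref{T:count} for most pairs of primes.

\begin{ques}
Let $\Gamma<\Lambda$ be convex cocompact with $\delta>\delta_0$, and suppose that it lies in no smaller congruence lattice. Is $\Gamma\backslash\Hy$ almost length equivalent to $X$?
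\end{ques}

The constant $\delta_0$ is effective, but we have not tried to make it small. The exponent $2\delta-1$ suggests $1/2$ as the natural limit of the method.

\subsection{Exceptional lengths}

A second moment estimate of this strength cannot exclude a sparse infinite set of missing lengths. In particular, Theorem \ref{T:modular} falls short of the full conjecture of \cite{BK4}, which concerns all large admissible traces. The corresponding problem for finite covers is the following.

\begin{ques}
Let $Y$ be a closed arithmetic hyperbolic surface with congruence closure $X$. Is $L(X)-L(Y)$ finite?
\end{ques}

\end{document}
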